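\documentclass[12pt]{article}

\title{A 5-flow theorem for graphs of high cyclic connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\supp{\operatorname{supp}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\one{{\mathbf 1}}

\begin{document}

\maketitle

\begin{abstract}
DeVos, McDonald, and Nurse extended Seymour's 6-flow theorem to functions whose boundary has prescribed support. We show that $\Z_6$ may be replaced by $\Z_5$ for every graph of minimum degree at least three whose cyclic edge-connectivity exceeds an absolute constant. In particular, Tutte's 5-flow conjecture holds for these graphs. Their circular flow number is in fact at most $4+o(1)$ as the cyclic connectivity grows, and the number 4 is best possible. For cubic graphs of sufficiently large girth, cyclic connectivity 21 is enough for a nowhere-zero 5-flow.
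\end{abstract}

Graphs are finite and may have loops and parallel edges. Given a digraph $G=(V,E)$, an abelian group $\Gamma$, and $\phi:E\to\Gamma$, the \emph{boundary} $\partial\phi(v)$ at a vertex $v$ is the sum of $\phi$ over the edges leaving $v$ minus its sum over the edges entering $v$. We call $\phi$ a \emph{flow} if $\partial\phi=0$, and \emph{nowhere-zero} if it never takes the value 0. An edge can always be reversed at the cost of negating its value, so none of our statements depends on the orientation. For $X\subseteq V$, let $d(X)$ count the edges between $X$ and $V\setminus X$. Tutte \cite{Tutte} conjectured in 1954 that every 2-edge-connected digraph has a nowhere-zero $\Z_5$-flow (equivalently, a nowhere-zero 5-flow). The smallest group order known to suffice is six.

\begin{theorem}[Seymour \cite{Seymour}]
\label{seymour}
A nowhere-zero $\Z_6$-flow exists in every 2-edge-connected digraph.
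\end{theorem}

This is the case $U=\emptyset$ of the following result, in which $\supp$ denotes support.

\begin{theorem}[DeVos, McDonald, and Nurse \cite{DMN}]
\label{dmn}
Let $G=(V,E)$ be a connected digraph and let $T\subseteq U\subseteq V$, with $|T|$ even and $|U|\ne1$. If $d(X)\ge2$ for all nonempty proper subsets $X$ of $V$ that avoid $U$, then there is a nowhere-zero $(\phi_2,\phi_3):E\to\Z_2\times\Z_3$ with $\supp\partial\phi_2=T$ and $\supp\partial\phi_3=U$.
\end{theorem}

So there is a nowhere-zero $\Z_6$-valued function whose boundary has support $U$. To obtain this for $\Z_5$ under the same hypotheses would be to prove Tutte's conjecture. We obtain it under an additional connectivity hypothesis. Say that $G$ is \emph{cyclically $k$-edge-connected} if it is connected, has at least $k$ edges, and satisfies $d(X)\ge k$ whenever both $G[X]$ and $G-X$ contain a cycle.

\begin{theorem}
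\label{five}
There is an absolute constant $K$ with the following property. If $G=(V,E)$ is a cyclically $K$-edge-connected digraph of minimum degree at least three, and $U\subseteq V$ has $|U|\ne1$, then there is a nowhere-zero $\phi:E\to\Z_5$ with $\supp\partial\phi=U$. In particular, $G$ has a nowhere-zero 5-flow.
\end{theorem}

We derive this from a sharper statement about the group $\R/\Z$. Write $\|x\|$ for the distance from $x$ to the nearest integer and $\one_T$ for the indicator function of $T$.

\begin{theorem}
\label{circle}
For every $\varepsilon>0$ and $t\ge0$ there is an integer $g$ such that the following hold for every digraph $G=(V,E)$ and every $T\subseteq V$ of even size at most $t$.
\begin{enumerate}[label=(\alph*)]
\item If $G$ is cubic, has girth at least $g$, and is cyclically $k$-edge-connected for some $k\ge5$, then there is $\phi:E\to\R/\Z$ with $\partial\phi=\frac12\one_T$ and $\|\phi(e)\|\ge\frac14-\frac1k-\varepsilon$ for all $e\in E$.
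\item If $G$ has minimum degree at least three and is cyclically $g$-edge-connected, then there is $\phi:E\to\R/\Z$ with $\partial\phi=\frac12\one_T$ and $\|\phi(e)\|\ge\frac14-\varepsilon$ for all $e\in E$.
\end{enumerate}
\end{theorem}

The \emph{circular flow number} of $G$ is the least $q$ for which some $\R/\Z$-flow has $\|\phi(e)\|\ge1/q$ on every edge, and it is at most 5 exactly when $G$ has a nowhere-zero 5-flow. Taking $T=\emptyset$ in (b) bounds this number by $4+o(1)$. Since $\frac14-\frac1{21}>\frac15$, part (a) gives a nowhere-zero 5-flow in every cyclically 21-edge-connected cubic graph of sufficiently large girth.

The constant $\frac14$ cannot be increased. Suppose a cubic graph has a flow with $\|\phi(e)\|>\frac14$ everywhere. At each vertex, the three outgoing values, read in $(\frac14,\frac34)$, add up to 1 or 2. Adjacent vertices have different sums, since otherwise the four edges leaving the pair would add up to 1 or 3. So the graph is bipartite. However, there are arbitrarily large non-bipartite cubic graphs with girth and cyclic connectivity as large as we please, for instance random cubic graphs conditioned on large girth \cite{Wormald}.

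Kochol \cite{K1,K2} showed that a smallest counterexample to Tutte's conjecture is cubic and cyclically 6-edge-connected, with girth at least 11. The closest earlier result in our direction is due to Steffen \cite{Steffen}: a cubic graph has a nowhere-zero 5-flow if its cyclic connectivity is at least $\frac52\omega-3$, where $\omega$ is the least number of odd cycles in a 2-factor. Mazzuoccolo and Steffen \cite{MS} handled cyclic connectivity 6 when $\omega\le4$. The point of Theorem \ref{five} is that $K$ does not depend on $\omega$; to our knowledge no constant was known to suffice. For 3-edge-connected graphs, Jaeger et al.\ \cite{JLPT} realize every zero-sum boundary, but over $\Z_6$. Jafari's recent bound \cite{Jafari} on the circular flow number is $6n/(n+2)$ for a 3-edge-connected cubic graph of order $n$, and so tends to 6.

Two natural goals remain out of reach here. Our $K$ is enormous, whereas Tutte's conjecture asks for cyclic connectivity 6 in cubic graphs. Also, Jaeger and Swart \cite{JS} conjectured that cyclically 7-edge-connected cubic graphs have nowhere-zero 4-flows, and we cannot remove the $\varepsilon$ from Theorem \ref{circle}(b) at any connectivity.

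In the proofs we use real-valued functions, and $\equiv$ means equality modulo 1. Inequalities between functions are pointwise. We write $b(X)=\sum_{v\in X}b(v)$ and $\mu_A=\one_A/|A|$. To \emph{send} $q$ along an edge from $x$ to $y$ is to add $q$ to its value if it is directed from $x$ to $y$, and $-q$ otherwise. We use the following known results.
\begin{itemize}
\item \emph{Hoffman's theorem} (see \cite{Schrijver}). Let $c\ge0$, $b:V\to\R$, and $w:V\to[0,\infty]$. If $|b(X)|\le c\,d(X)+w(X)$ for all $X\subseteq V$, then some $f:E\to[-c,c]$ has $|b+\partial f|\le w$.
\item \emph{Integrality} (see \cite{Schrijver}). A real function with integer boundary can be rounded up or down on each edge to an integer function with the same boundary.
\item \emph{Jafari's theorem} \cite{Jafari}, which builds on a lemma of Alon, Buci\'c, and Davies (see \cite{Naserasr} for a second proof and for this formulation). If $G$ has $k$ edge-disjoint spanning trees and $b:V\to\R$ has integer sum, then some $f$ with $|f|\le\frac1{2k}$ has $b+\partial f\equiv0$.
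\item \emph{Haxell's theorem} \cite{Haxell}. If the vertices of a graph of maximum degree $D\ge 1$ are partitioned into classes of size at least $2D$, then some independent set meets every class.
\item \emph{The Local Lemma} (see \cite{AS}). If each of finitely many events has probability at most $p$ and is mutually independent of all but $D$ of the others, and $3p(D+1)\le1$, then with positive probability none occurs.
\end{itemize}

Here is the plan for Theorem \ref{circle}(a). We start from a function with values $\frac14$ and $\frac12$ which has the right boundary apart from a very small error. It comes with many \emph{switches}, each able to cancel one unit of error that is spread over a particular set of vertices. We then move the error into expanding pieces of the graph, make its total in each piece an integer, and gather it at the switches. Our first lemma will make the totals integers.

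\begin{lemma}
\label{terminals}
Let $G=(V,E)$ be a digraph and let $W\subseteq V$ be nonempty. Suppose that every edge-cut separating two vertices of $W$ has at least $k$ edges. If $b:W\to\R$ has integer sum, then some $f$ with $|f|\le1/k$ has $b+\partial f\equiv0$ on $W$ and $\partial f=0$ elsewhere.
\end{lemma}

\begin{proof}
We may assume $|W|\ge2$. Double every edge. All degrees are now even, so by Mader's theorem \cite{Mader} the vertices outside $W$ can be split off completely, one by one, without lowering the edge-connectivity between any two remaining vertices. The result is a $2k$-edge-connected graph on $W$ whose edges represent edge-disjoint trails of the doubled graph. By the theorem of Nash-Williams and Tutte it has $k$ edge-disjoint spanning trees. Apply Jafari's theorem and send the value of each edge along its trail. Each edge of $G$ receives at most two contributions, each of size at most $\frac1{2k}$.
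\end{proof}

Next we find the pieces, in the spirit of Koml\'os and Szemer\'edi \cite{KS}. For $X\subseteq B\subseteq V$, let $d_B(X)$ count the edges between $X$ and $B\setminus X$.

\begin{lemma}
\label{pieces}
Let $0<\delta\le\frac12$ and let $G$ be cubic with girth at least $\delta^{-4}$. There is a nonempty family of disjoint vertex sets, called \emph{pieces}, each containing a cycle, such that
\begin{enumerate}[label=(\roman*)]
\item $d(X)\ge\delta|X|$ if $X$ avoids all pieces,
\item $d(X)\le2d_B(X)+2\delta|X|$ if $X$ is a subset of a piece $B$, and
\item $d_B(X)\ge\frac1{16}|X|^{3/4}$ if $X$ is a subset of a piece $B$ and $|X|\le|B|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(x)=\delta x+\frac12x^{3/4}$, and call a nonempty set $X$ \emph{thin} if $d(X)\le h(|X|)$. Note that $V$ is thin. For as long as possible, choose as the next piece a minimal thin set disjoint from the earlier ones. Then (i) holds. A nonempty set $X$ inducing a forest has $d(X)\ge|X|+2>h(|X|)$. Hence each piece $B$ contains a cycle, so $|B|\ge\delta^{-4}$ and $h(|B|)\le2\delta|B|$.

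Let $\emptyset\ne X\subseteq B$, and put $x=|X|$ and $y=|B\setminus X|$. Minimality gives $d(B\setminus X)\ge h(y)$, and so
\[ d(X)=2d_B(X)+d(B)-d(B\setminus X)\le2d_B(X)+h(x+y)-h(y). \]
By concavity $h(x+y)-h(y)\le x\,h(x+y)/(x+y)\le2\delta x$, which proves (ii). If $x\le y$, then also $d(X)\ge h(x)$. Thus $2d_B(X)\ge h(x)+h(y)-h(x+y)\ge\frac12(x^{3/4}-\frac34xy^{-1/4})\ge\frac18x^{3/4}$, which proves (iii).
\end{proof}

The following lemma gathers the error. Its proof places repelling charges so as to minimize their energy. The idea that such charges stay apart comes from Lieb's argument for Coulomb gases (see \cite{RS}), and the level-set estimate is of the kind used by Benjamini and Kozma \cite{BK}. It is essential that $C$ does not depend on $m$.

\begin{lemma}
\label{gather}
There is an absolute constant $C$ for which the following holds. Let $H$ be a digraph of maximum degree at most three in which $d(X)\ge\frac1{16}|X|^{3/4}$ whenever $|X|\le|V(H)|/2$. Let $m,N$ be positive integers, let $\eta=N^{-2}3^{-m-2}$, and let $\rho:V(H)\to[0,\eta]$ have integer sum $n$. Let $\mathcal A$ be a family of $N$-element vertex sets such that every ball of radius $m$ centred in $\supp\rho$ contains a member of $\mathcal A$. Then there are pairwise disjoint $A_1,\dots,A_n\in\mathcal A$ and a function $f$ with $|f|\le CN^{-1/4}$ such that $\rho+\partial f=\sum_i\mu_{A_i}$.
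\end{lemma}

\begin{proof}
We may assume $n\ge1$. For $u:V(H)\to\R$, let $\nabla u(e)=u(x)-u(y)$ when $e$ is directed from $x$ to $y$, and let $\Delta u=\partial\nabla u$. So $\Delta u(x)$ is the sum of $u(x)-u(y)$ over the edges $xy$ at $x$. Put $\nu=\rho/n$. Since $H$ is connected, each $A\in\mathcal A$ determines a unique $u_A$ with $\Delta u_A=\mu_A-\nu$ and $\langle\nu,u_A\rangle=0$.

We claim that $|u_A|\le C_0N^{-1/4}$ for an absolute constant $C_0$. Let $u$ be $u_A$ or $-u_A$, and consider a set $X=\{v:u(v)\ge a\}$ of size $x$, where $1\le x\le|V(H)|/2$. Both $\mu_A$ and $\nu$ have sum 1 and are bounded by $1/N$. So the drops of $u$ along the $d(X)$ edges out of $X$, which are positive, add up to
\[ \Delta u(X)\le\min\{1,x/N\}\le(x/N)^{1/4}. \]
At least half of these drops are therefore at most $32N^{-1/4}x^{-1/2}$. Lowering $a$ by this amount adds at least $d(X)/6\ge x^{3/4}/96$ vertices to $X$. Start with $a=\max u$ and repeat this step until $X$ contains more than half of the vertices. At most $97\cdot2^{i/4}$ steps begin with $2^i\le x<2^{i+1}$, so in total $a$ decreases by at most $C_1N^{-1/4}$, where $C_1=32\cdot97\sum_{i\ge0}2^{-i/4}$. Hence some vertex has a value within $C_1N^{-1/4}$ of both the maximum and the minimum of $u_A$. Since $\langle\nu,u_A\rangle=0$, the claim follows with $C_0=2C_1$.

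The quantity $\langle\mu_A,u_{A'}\rangle=\langle\nabla u_A,\nabla u_{A'}\rangle$ is symmetric in $A$ and $A'$. Choose $A_1,\dots,A_n\in\mathcal A$, with repetitions allowed, to minimize $\sum_{i<j}\langle\mu_{A_i},u_{A_j}\rangle$. Let $u=\sum_iu_{A_i}$ and $f=\nabla u$. Then $\rho+\partial f=\sum_i\mu_{A_i}$.

Fix $j$, and let $w$ be $u-u_{A_j}$ shifted by a constant so that its minimum is 0. By our choice, $A_j$ minimizes the average of $w$ among all members of $\mathcal A$. Moreover,
\[ \Delta w=\sum_{i\ne j}\mu_{A_i}-(n-1)\nu\ge-\rho. \]
If $w$ vanishes at a vertex outside $\supp\rho$, then it also vanishes at all neighbours of that vertex. Hence $w(v)=0$ for some $v\in\supp\rho$. For adjacent $x,y$, the inequalities $w\ge0$ and $\Delta w(x)\ge-\eta$ give $w(y)+\eta\le3(w(x)+\eta)$. Thus $w\le3^m\eta$ on the ball of radius $m$ about $v$, which contains a member of $\mathcal A$. So the average of $w$ on $A_j$ is at most $3^m\eta$, and therefore
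\begin{equation}
\label{low}
w\le N3^m\eta=\tfrac1{9N}\quad\text{on }A_j.
\end{equation}
It follows that $\Delta w\le3w\le\frac1{3N}$ on $A_j$. On $A_i$ with $i\ne j$ we have $\Delta w\ge\frac1N-\eta>\frac1{3N}$. So the chosen sets are pairwise disjoint.

Finally, $\Delta u\le0$ outside $\bigcup_jA_j$, so $u$ attains its maximum at some $x\in\bigcup_jA_j$. For every vertex $y$, (\ref{low}) and the claim give $u(x)-u(y)\le\frac1{9N}+2C_0N^{-1/4}$. This proves the lemma with $C=2C_0+1$.
\end{proof}

Now we construct the starting function and the switches. As in \cite{Steffen} we work from a 2-factor, but we make independent random choices along its cycles. Note that the switches are found within distance about $s$, while the error is only $4^{-s}$. This will beat the factor $3^{-m}$ in Lemma \ref{gather}.

\begin{lemma}
\label{start}
Let $r\ge1$ and $t\ge0$ be integers, put $N=2^{r+2}$ and $R=2r+3$, and let $s$ be a sufficiently large integer in terms of $r$ and $t$. Let $G=(V,E)$ be a bridgeless cubic digraph of girth at least $2^{7s}$, and let $T\subseteq V$ have $|T|\le t$. Then there are $\psi,\psi':E\to\R$ and $\beta:V\to\R$ with
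\[ \|\psi\|\ge\tfrac14,\qquad|\psi'|\le\tfrac1N,\qquad|\beta|\le4^{-s},\qquad\partial(\psi+\psi')\equiv\tfrac12\one_T+\beta, \]
and a family of functions $\chi:E\to\R$, called \emph{switches}, each having a \emph{sign} $\sigma=\pm1$ and a \emph{target} $A\subseteq V$ of size $N$, such that
\begin{enumerate}[label=(\roman*)]
\item $\partial\chi\equiv-\sigma\mu_A$ and $\|\psi+\chi\|\ge\frac14$ for each switch,
\item distinct switches have disjoint supports and disjoint targets, and
\item every ball of radius $s+R$ contains the target of a switch of each sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants depend only on $r$ and $t$. By Petersen's theorem, $E$ can be partitioned into a perfect matching $M$ and a 2-factor $F$. Divide the vertices of each cycle of $F$ into paths with between $2^{6s}$ and $2^{6s+1}$ vertices. In each of these paths choose $\Omega(2^{6s}/s^2)$ disjoint subpaths with $3s^2$ vertices, all at distance more than $2R$ from $T$. (Distances are measured in $G$.) Each chosen subpath is within distance $5s$ of $O(s^22^{5s})$ others. By Haxell's theorem we may select one subpath from each path so that any two selected subpaths are at distance more than $5s$. Call these the \emph{windows}.

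The edges of $F$ outside the windows form paths of length less than $2^{6s+2}$, which we call \emph{segments}. By the girth assumption, if two vertices of a segment are joined by a path of length $O(s^2)$, then that path lies in the segment. Let the \emph{sites} be a maximal set of vertices at distance more than $2R$ from each other, from the windows, and from $T$.

We are going to reorient $F$, and the words source and sink will refer to $F$ alone. A vertex is \emph{proper} if either it lies outside $T$ and is a source or a sink, or it lies in $T$ and is neither. Each segment has exactly two orientations making all its internal vertices proper, and each is the reverse of the other. Choose one uniformly at random, independently for each segment.

Let $x$ be a vertex that lies in a window or is joined to a site by a path in $F$ of length at most two. Define $\pi_x:E\to\R$ as follows. First send $\frac14$ from $x$ along its $M$-edge. Then do the following $r$ times. For every amount that has just arrived at a vertex $y$ along an $M$-edge, send half of it along each $F$-edge at $y$ and onward along the next $M$-edge. We call these vertices $y$ the \emph{forks} of $x$. The support of $\pi_x$ is a tree within distance $2r+1$ of $x$. It has $2^r-1$ forks, all outside $T$ and the windows, and $2^r$ \emph{tips} at which the process ends. We have $|\pi_x|\le\frac14$, and $\partial\pi_x$ is $\frac14$ at $x$, is $-\frac1N$ at each tip, and is zero elsewhere.

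Call $x$ \emph{positive} if all its forks are sources, and \emph{negative} if they are all sinks. On $F$ we have $\pi_x\ge0$ in the first case and $-\pi_x\ge0$ in the second. For a site $z$, let $z_{-2}z_{-1}zz_1z_2$ be the path of $F$ centred at $z$. Call $z$ \emph{$(+1)$-good} if it is a sink and the four vertices $z_i$ are positive, and \emph{$(-1)$-good} if it is a source and the four vertices $z_i$ are negative. We claim that the segments can be oriented so that
\begin{itemize}
\item every window contains three consecutive positive vertices, and
\item every ball of radius $s$ contains a $\sigma$-good site for both signs $\sigma$.
\end{itemize}

Split a window into $s^2$ consecutive triples. Any two forks of vertices of this window are joined by a path of length $O(s^2)$ that uses an $M$-edge, so they lie on different segments. Each triple is therefore entirely positive with probability at least $2^{-N}$, independently of the other triples. In the same way, a site is $\sigma$-good with probability at least $2^{-N}$.

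Now consider a ball of radius $s$. It meets at most one window. Each of the at least $2^{s-2R}$ vertices in the concentric ball of radius $s-2R$ is within distance $2R$ of a site, a window, or $T$. So our ball contains $\Omega(2^s)$ sites. The balls of radius $R$ about these sites are disjoint, and each meets $O(1)$ segments. A segment has only $O(s)$ vertices in the concentric ball of radius $s+R$. Hence each of these small balls shares a segment with $O(s)$ others, and we can select $s^2$ of the sites so that no two of their balls share a segment. The events that these sites are $\sigma$-good are independent.

Thus we have a bad event for each window, and one for each ball and sign, each of probability at most $(1-2^{-N})^{s^2}$. Each event depends on $O(s^2)$ segments, and each segment affects $2^{O(s)}$ events. For large $s$ the Local Lemma proves the claim.

In each window choose three consecutive positive vertices, and call the middle one $x$. Orient the window, working from both ends towards $x$, so that all its vertices except possibly $x$ are proper. Let $\psi_0$ be $\frac14$ on $F$ and $\frac12$ on $M$. Then $\partial\psi_0\equiv\frac12\one_T$ at all proper vertices. An improper vertex $x$ is not in $T$, has $\partial\psi_0(x)\equiv\frac12$, and is the tail of an edge $xx'$ of $F$. For each such $x$, send $\frac14$ from $x$ to $x'$ and add $\pi_x+\pi_{x'}$. Call the resulting function $\psi$. Since $x$ and $x'$ are positive, $\psi$ takes values in $[\frac14,\frac34]$. Its boundary is congruent to $\frac12\one_T$ except for an error of $-\frac1N$ at each tip of these trees.

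To define $\psi'$, send $\frac1N$ onward from each of these tips, moving away from $x$ and dividing the amount equally between the two available edges at each of $2s$ steps. All the trees used here are disjoint, because the girth is large and the windows are more than $5s$ apart. So $|\psi'|\le\frac1N$, and the remaining error $\beta$ satisfies $|\beta|\le4^{-s}$.

Finally, let $z$ be a $\sigma$-good site. Send $\frac12$ from $z$ to each of $z_1$ and $z_{-1}$, send $\frac14$ from $z_1$ to $z_2$ and from $z_{-1}$ to $z_{-2}$, and add the four functions $\pi_{z_i}$. Let $\chi$ be $\sigma$ times the result, and let $A$ consist of the $4\cdot2^r=N$ tips. Then $\partial\chi=\sigma(\one_{\{z\}}-\mu_A)\equiv-\sigma\mu_A$. Both $A$ and the support of $\chi$ lie within distance $R$ of $z$, where $\psi=\psi_0$. On the two $F$-edges at $z$ we have $\psi+\chi=-\frac14$. On the other $F$-edges $0\le\chi\le\frac14$, and on $M$ we have $|\chi|\le\frac14$. This proves (i). Parts (ii) and (iii) follow from the spacing of the sites and from the claim.
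\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}(a)]
Let $C$ be as in Lemma \ref{gather}. Choose $r\ge1$ so that $N=2^{r+2}$ satisfies $2/N+2CN^{-1/4}\le\varepsilon/2$, and let $R=2r+3$. Put $m=s+R$ and $\delta=N4^{-s}$, where $s$ is large enough for Lemma \ref{start} and also for
\begin{equation}
\label{constants}
12\cdot2^m\delta\le\min\{1,\varepsilon/2\}\qquad\text{and}\qquad7\delta\le N^{-2}3^{-m-2}.
\end{equation}
Let $g=2^{8s}$, so that $g\ge\delta^{-4}$. Our graph $G$ is bridgeless, since both sides of a bridge in a cubic graph contain cycles. Take $\psi,\psi',\beta$ and the switches from Lemma \ref{start}, and take the pieces from Lemma \ref{pieces}. Since $|T|$ is even, $\beta(V)$ is an integer.

If $X$ avoids all pieces, then $|\beta(X)|\le4^{-s}|X|\le d(X)/N$. Apply Hoffman's theorem with $w=\infty$ on the pieces and $w=0$ elsewhere. This gives $f_1$ with $|f_1|\le1/N$ such that $\beta+\partial f_1$ vanishes outside the pieces. We may set $f_1$ to zero on every edge with both ends in one piece.

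Next contract each piece to a vertex. Every piece contains a cycle, so every cut separating two contracted vertices has at least $k$ edges. Lemma \ref{terminals} gives $f_2$ with $|f_2|\le1/k$, also zero inside each piece, such that
\[ b=\beta+\partial(f_1+f_2) \]
vanishes outside the pieces and has integer sum on each piece. Put $\lambda=1/k+1/N<1$.

Fix a piece $B$. By Lemma \ref{pieces}(ii), every $X\subseteq B$ satisfies
\begin{equation}
\label{demand}
|b(X)|\le4^{-s}|X|+\lambda\big(d(X)-d_B(X)\big)\le\lambda d_B(X)+3\delta|X|.
\end{equation}
Let $I$ be the set of vertices whose ball of radius $m$ in $G$ is contained in $B$. Every vertex of $X\setminus I$ starts a path of length at most $m$ whose last edge leaves $X$. A given edge serves fewer than $2^m$ vertices in this way, so
\[ |X\setminus I|\le2^md(X)\le2^{m+1}d_B(X)+2^{m+1}\delta|X|\le2^{m+1}d_B(X)+\tfrac12|X|. \]
Thus $|X|\le2|X\cap I|+2^{m+2}d_B(X)$. In particular $|I|\ge|B|/2\ge1/\delta$. Substituting into (\ref{demand}) and using (\ref{constants}), we find
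\[ |b(X)|\le(\lambda+\varepsilon/2)\,d_B(X)+6\delta|X\cap I|. \]
By Hoffman's theorem there is a function $f^B$ on the edges of $G[B]$, with $|f^B|\le\lambda+\varepsilon/2$, such that the restriction $\rho$ of $b+\partial f^B$ to $B$ is supported on $I$ and has $|\rho|\le6\delta$.

The sum of $\rho$ is an integer. So by adding the same constant, less than $1/|I|$, to the positive and negative parts of $\rho$ on $I$, we can write $\rho=\rho_+-\rho_-$, where $\rho_+$ and $\rho_-$ are supported on $I$, take values in $[0,7\delta]$, and have integer sums. For each sign, apply Lemma \ref{gather} to $G[B]$ and $\rho_\pm$, taking for $\mathcal A$ the targets contained in $B$ of the switches of that sign. The hypotheses hold by Lemma \ref{pieces}(iii), Lemma \ref{start}(iii), and (\ref{constants}). We obtain functions $f_\pm^B$ on the edges of $G[B]$ with $|f^B_\pm|\le CN^{-1/4}$, and a set of distinct switches with targets in $B$, such that
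\[ \rho+\partial(f_+^B-f_-^B)=\sum\sigma\mu_A, \]
where the sum runs over the signs and targets of these switches.

Do this for every piece, and let $\chi^*$ be the sum of all the switches used. No switch is used twice, so $\|\psi+\chi^*\|\ge\frac14$. Define
\[ \phi=(\psi+\chi^*)+\psi'+f_1+f_2+\sum_B\big(f^B+f^B_+-f^B_-\big). \]
By Lemma \ref{start}(i) we have $\partial\phi\equiv\frac12\one_T$. Since $f_1+f_2$ vanishes inside each piece, on every edge the terms following $\psi+\chi^*$ contribute at most $1/N+\lambda+\varepsilon/2+2CN^{-1/4}\le1/k+\varepsilon$ in absolute value. So $\|\phi\|\ge\frac14-\frac1k-\varepsilon$.
\end{proof}

For part (b) we need a reduction to cubic graphs that keeps the cyclic connectivity high.

\begin{lemma}
\label{cubic}
Let $k\ge3$, and let $G=(V,E)$ be a cyclically $17k^3$-edge-connected graph of minimum degree at least three. Then each vertex of $G$ can be expanded into a connected subgraph so as to obtain a cyclically $k$-edge-connected cubic graph $G'$ of girth at least $k$.
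\end{lemma}

\begin{proof}
Write $\deg(Z)$ for the sum of the degrees in $Z\subseteq V$. If $G[Z]$ is a forest, then $\deg(Z)\le d(Z)+2|Z|\le d(Z)+\frac23\deg(Z)$, so $\deg(Z)\le3d(Z)$. In the other direction, every $Z$ with $\deg(Z)\le8k^3$ induces a forest. Otherwise $G-Z$ would be a forest, and $G$ would have at most $2\deg(Z)<17k^3$ edges.

Let $L=8k^2$. Call a vertex \emph{small} if its degree is less than $k$, and expand each small vertex into a tree so that all new vertices have degree three. Expand every other vertex $v$ into a \emph{blob}, as follows. Take a large cyclically $k$-edge-connected cubic graph of girth greater than $L$ \cite{Wormald}, subdivide $\deg(v)$ of its edges at pairwise distance greater than $L$, and attach the ends of the edges at $v$ to the subdividing vertices. A cycle of length at most $L$ in $G'$ cannot meet a blob, so it would give a cycle of $G$ on at most $L$ small vertices. Their degree sum is at most $8k^3$, so this is impossible. Hence $G'$ has girth greater than $L$.

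Suppose a cut of $G'$ with fewer than $k$ edges has a cycle, and hence more than $L$ vertices, on each side. In each blob, one side of the cut induces a forest. A component of this forest with $a$ non-subdividing vertices is incident with $a+2$ cut edges of the blob. So $a<k$, and the component contains at most one subdividing vertex. Moving all these components to the other side moves fewer than $k$ vertices and does not enlarge the cut. We now have a cut with fewer than $k$ edges that splits no blob, and whose sides $X_1,X_2$ each have more than $7k^2$ vertices.

Let $Z_i$ be the set of vertices of $G$ whose expansion meets $X_i$. Then $Z_1\cap Z_2$ consists of fewer than $k$ small vertices, and so $d(Z_1)\le k+k^2\le2k^2$. Hence $Z_1$ or its complement induces a forest, and has degree sum at most $6k^2$. In the second case $\deg(Z_2)\le7k^2$, so $Z_2$ induces a forest. We may therefore assume that $G[Z_1]$ is a forest and $\deg(Z_1)\le7k^2$. Since $|X_1|>7k^2$, some $v\in Z_1$ is not small. Now $k$ edges at $v$ extend to paths that end outside $Z_1$ and share no vertex of $Z_1$ except $v$. These give $k$ edge-disjoint paths in $G'$ from the blob of $v$ to $X_2$, a contradiction.
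\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}(b)]
Choose an integer $k\ge\max\{5,2/\varepsilon\}$ that is at least the girth required in part (a) for $\varepsilon/2$ and $t$. Let $G$ be cyclically $17k^3$-edge-connected, and take $G'$ from Lemma \ref{cubic}. Form $T'$ by choosing one vertex from the expansion of each vertex of $T$. Apply part (a) to $G'$ and $T'$, and restrict the resulting function to the edges of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Let $K_0\ge3$ be a value of $g$ for Theorem \ref{circle}(b) with $\varepsilon=\frac1{40}$ and $t=0$, and let $K\ge K_0$ be one for $\varepsilon=\frac1{40}$ and $t=K_0$. For $S\subseteq V$, let $G_S$ be obtained from $G$ by adding a vertex $a$ and an edge from $a$ to each vertex of $S$. It suffices to find a nowhere-zero $\Z_5$-flow in $G_U$, since its restriction to $E$ has boundary with support $U$.

Observe that if a real function $\phi$ has values in $(\frac15,\frac45)$ and integer boundary, then by integrality some $\theta$ with values in $\{1,2,3,4\}$ has $\partial\theta=5\,\partial\phi$. Modulo 5, this $\theta$ is a nowhere-zero flow.

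First suppose $|U|\ge K_0$. Consider a cut of $G_U$ with sides $X\cup\{a\}$ and $V\setminus X$, where $G-X$ contains a cycle. If $G[X]$ contains a cycle, then the cut has at least $K$ edges. Otherwise $d(X)\ge|X|$ in $G$, so the cut has at least $|X|+|U\setminus X|\ge K_0$ edges. Thus $G_U$ is cyclically $K_0$-edge-connected and has minimum degree at least three. Theorem \ref{circle}(b) with $T=\emptyset$ and our observation finish this case.

Now suppose $|U|<K_0$. Let $T=U$ if $|U|$ is even, and otherwise let $T=U\setminus\{u\}$ for some $u\in U$. Apply Theorem \ref{circle}(b) to $G$ and $T$, and give the value $\frac12$ to each edge at $a$. This yields a function $\phi$ on $G_T$ with values in $(\frac15,\frac45)$ and integer boundary. Take $\theta$ as above. If $T=U$ we are done.

Otherwise $T\ne\emptyset$ because $|U|\ne1$, so $G_T$ is connected. Let $X$ be the set of vertices reachable from $u$ along paths whose forward edges have $\theta<4$ and whose backward edges have $\theta>1$. If $a\notin X$, then $\theta=4$ on all edges leaving $X$ and $\theta=1$ on all edges entering $X$, and there is at least one such edge. This gives $\partial\theta(X)>5\,\partial\phi(X)$, a contradiction. So we may send one unit along such a path from $u$ to $a$, and return it on a new edge from $a$ to $u$. Modulo 5, the result is a nowhere-zero flow of $G_U$.
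\end{proof}

\end{document}
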